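\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amssymb,dsfont}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\I}{\mathds{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tens}{\otimes}
\newcommand{\vtens}{\,\bar{\otimes}\,}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sr}{\mathsf{r}}
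\newcommand{\sd}{\mathsf{d}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\W}{\mathrm{W}^*}
\newcommand{\Linf}{\mathrm{L}^\infty}
\newcommand{\C}{\mathrm{C}}
\newcommand{\is}[2]{\left(#1\,\middle|\,#2\right)}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Quantum $p$-adic Groups and their Embeddable Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\mathbb{Q}_p$, with $p$ odd, and let $G$ be a split adjoint group of type $A$, $D$ or $E$. We construct deformations of Drinfeld--Jimbo type of $G(F)$ and of its Borel subgroup. They are locally compact quantum groups with explicit Haar weights. The construction rests on a new unitary solution of the pentagon equation, obtained from Coleman's $p$-adic dilogarithm. The group law and the Haar measure of $G(F)$ are recovered as the $p$-adic deformation parameter tends to zero. The quotients of $G(F)$ by small compact open subgroups deform to co-compact embeddable quantum homogeneous spaces which are not of quotient type.
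\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Reductive groups over local fields are among the central examples of locally compact groups. In the theory of locally compact quantum groups \cite{KV,KVvN} their Drinfeld--Jimbo deformations have so far been an archimedean phenomenon. The list includes compact and complex semisimple groups (see \cite{PW}) and Woronowicz's quantum ``$az+b$'' group \cite{Wor}. Recently, totally positive parts of split real groups were added by De Commer, Schrader, Shapiro and Voigt \cite{DSSV} and by De Commer, Janssens and Malfait \cite{DJM}.

The same gap appears in the theory of homogeneous spaces. Building on work of Podle\'s and Vaes, Kasprzak and So{\l}tan \cite{KS} introduced \emph{embeddable} quantum homogeneous spaces and, among them, the \emph{co-compact} ones. Classically these are the quotients by compact subgroups. Two main families are the Riemannian symmetric spaces and the discrete spaces $G(F)/K$, where $F$ is a $p$-adic field and $K$ is compact and open. For the second family the quantum group which ought to act was missing.

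Several kinds of quantum groups over $p$-adic fields are known. There are bicrossed products \cite{BSV} and cocycle twists of affine groups \cite{Jon,BGNT}. These correspond to Lie bialgebras of matched pairs and to triangular Lie bialgebras, and the standard Lie bialgebra of a simple group is of neither kind. Soibelman's $p$-adic quantum groups \cite{Soi} do deform the standard structure, but they have $p$-adic coefficients and do not act on Hilbert spaces. Garoufalidis and Kashaev \cite{GK} found the quantum dilogarithm $(x,\eta)\mapsto\eta(1+x)$ on $F^\times\times\widehat{F^\times}$, which contains no deformation parameter.

In this paper $G$ is any split adjoint simply laced group, for example $\mathrm{PGL}_n$ or $E_8$, and $B$ is its Borel subgroup. For $p$ odd and every sufficiently small $\hbar\in F^\times$ of even valuation we obtain
\begin{itemize}
\item[$\blacktriangleright$] a unitary quantum dilogarithm depending on $\hbar$ (Theorems \ref{exist} and \ref{pent}),
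\item[$\blacktriangleright$] locally compact quantum groups $\BB$ and $\GG$ (Theorems \ref{borel} and \ref{main}),
\item[$\blacktriangleright$] convergence of their comultiplications and Haar weights to those of $B(F)$ and $G(F)$, in a local sense (Theorem \ref{limit}),
\item[$\blacktriangleright$] co-compact embeddable quantum homogeneous spaces deforming $G(F)/K$ for small $K$, none of them of quotient type (Theorem \ref{homog}).
\end{itemize}
The Poisson structure being quantized is the standard one, twisted in the Cartan direction according to an orientation of the Dynkin diagram. For $\mathrm{PGL}_2$ there is no twist. We do not treat $p=2$ or the remaining Dynkin types.

The main new idea is to quantize the map $(a,b)\mapsto(a,b(1+a))$ on a Hilbert space with one basis vector for each ``Planck cell'' of $(F^\times)^2$. A matrix entry is the square root of the probability of passing from one cell to another, multiplied by a phase given by Coleman's dilogarithm \cite{Col}. Over the reals such a recipe is only a semiclassical approximation. Over $F$ it is exactly unitary and exactly satisfies the pentagon equation.

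The passage from a dilogarithm to quantum groups uses ideas familiar from the archimedean case. In rank one we follow Woronowicz \cite{Wor} and Kashaev \cite{Kas}, in the framework of Gaussian groups of Andersen and Kashaev (see \cite[Section 2.1]{GK}). In higher rank we use Lusztig's factorization coordinates \cite{Lus} and the Fock--Goncharov form of quantum mutations \cite{FG}; cluster methods are also the basis of \cite{DSSV}. The semisimple groups come from the double construction of \cite{PW,BV}.

Section \ref{prel} fixes the notation and Section \ref{dilog} constructs the dilogarithm. Sections \ref{axb}, \ref{borelSect} and \ref{ssSect} deal with the ``$ax+b$'' group, Borel groups and semisimple groups. The classical limit is the subject of Section \ref{limitSect}, and homogeneous spaces are studied in Section \ref{homSect}.

\section{Preliminaries}\label{prel}

A locally compact quantum group is a von Neumann algebra with a coassociative comultiplication, a left invariant n.s.f.~weight $\varphi$ and a right invariant n.s.f.~weight $\psi$ (\cite[Definition 1.1]{KVvN}). Invariance is required on positive elements of finite weight. It then holds on all positive elements, also after tensoring with an auxiliary von Neumann algebra (\cite[Proposition 3.1]{KVvN}). For homogeneous spaces we use the terminology of \cite{KS}.

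Let $\beta\colon M\to M\vtens N$ be a normal unital $*$-homomorphism. We call an n.s.f.~weight $\psi$ on $M$ \emph{invariant for $\beta$} if $(\psi\tens\id)\beta(x)=\psi(x)\I$ for all $x\geq0$ with $\psi(x)<\infty$. The same terminology, and the next lemma, apply to maps into $N\vtens M$.

\begin{lemma}\label{comp}
If $\psi$ is invariant for $\beta_1$ and $\beta_2$, then it is invariant for $(\beta_1\tens\id)\beta_2$.
\end{lemma}

\begin{proof}
The closed positive quadratic form $(\psi\tens\id\tens\id)(\beta_1\tens\id)\beta_2(x)$ equals $\psi(x)\|\cdot\|^2$ on simple tensors. By polarization the same holds on their span, and by closedness it holds everywhere.
\end{proof}

\subsection{The $p$-adic dilogarithm}

Let $F/\mathbb{Q}_p$ be finite, with $p$ odd. Let $v$ be the valuation with $v(F^\times)=\ZZ$, let $\pp$ be the maximal ideal and let $|x|=q^{-v(x)}$ be the normalized absolute value. For positive integers $n$ we have
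\begin{equation}\label{val}
v(n)\leq\tfrac12(n-1)v(p).
\end{equation}
Fix a character $\ee_0$ of $F$ which is trivial on the ring of integers but not on $\pp^{-1}$. The deformation parameter is an element
\[
\hbar\in F^\times,\qquad v(\hbar)=2m,\qquad m>v(p).
\]
Put $\ee(x)=\ee_0(x/\hbar)$ and extend $\ee$ to a character of the abstract group $\CC_p$. Put also
\[
L=1+\pp^m,\qquad T=F^\times/L,\qquad\bb(x,y)=\ee\bigl(\tfrac12\log x\log y\bigr),
\]
where $\log p=0$. The symmetric bicharacter $\bb$ of $F^\times$ is trivial on $L\times L$.

Coleman \cite[Section VI]{Col} extended the series $\Li_2(z)=\sum z^k/k^2$ to $\CC_p\setminus\{1\}$ and studied $D(z)=\Li_2(z)+\frac12\log z\log(1-z)$. This function is given by a convergent power series on each disc missing $0$ and $1$. It satisfies $D(1/z)=D(1-z)=-D(z)$ and the five term relation. For $S(x)=D(-x)$ we thus have
\begin{gather}
dS=\tfrac12\bigl(\log x\;d\log(1+x)-\log(1+x)\;d\log x\bigr),\label{dS}\\
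S(a)+S\bigl(b(1+a)\bigr)=S(b)+S\bigl(\tfrac{ab}{1+b}\bigr)+S\bigl(\tfrac{a}{1+b+ab}\bigr).\label{five}
\end{gather}

\subsection{Weyl algebras}

Define a locally compact abelian group, to be written additively, by
\[
\Gamma=\bigl\{(x,\eta)\in F^\times\times\widehat{F^\times}\bigm|\eta=\bb(x,\cdot)\text{ on }L\bigr\}\Big/\bigl\{(u,\bb(u,\cdot)^{-1})\bigm|u\in L\bigr\}.
\]
The denominator is isotropic for the quadratic form $\langle x,\eta\rangle=\eta(x)$, and the numerator is its annihilator. Hence $\langle\cdot\rangle$ descends to $\Gamma$, and the bicharacter $\chi(\gamma,\gamma')=\langle\gamma+\gamma'\rangle\langle\gamma\rangle^{-1}\langle\gamma'\rangle^{-1}$ identifies $\Gamma$ with its dual. The map $(x,\eta)\mapsto xL$ is a surjection onto $T$ with compact open kernel $\widehat T$. We write $|(x,\eta)|=|x|$.

By a \emph{lattice} we mean a free abelian group $\Lambda$ of finite rank with an integral skew form $(\cdot,\cdot)$. Let $\W(\Lambda)$ be the twisted group von Neumann algebra of $\Lambda\tens\Gamma$. It is generated by unitary representations $U_\lambda$ of $\Gamma$, for $\lambda\in\Lambda$, with
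\[
U_\lambda(\gamma)U_\nu(\gamma')=\chi(\gamma,\gamma')^{(\lambda,\nu)}U_\nu(\gamma')U_\lambda(\gamma),\qquad
U_\lambda(\gamma)U_\nu(\gamma)=\langle\gamma\rangle^{(\lambda,\nu)}U_{\lambda+\nu}(\gamma).
\]
A form preserving isomorphism onto a direct summand of another lattice induces a normal embedding of algebras, which we call \emph{monomial}. Orthogonal sums give tensor products.

We regard a primitive vector $\lambda$ as a $\Gamma$-valued observable by writing $U_\lambda(\gamma)=\chi(\lambda,\gamma)$. This defines $f(\lambda)$ for all $f\in\Linf(\Gamma)$. The dual action $\theta$ of $\Hom(\Lambda,\Gamma)$ is given by $\theta_s(f(\lambda))=f(\lambda+s(\lambda))$, and $\Ad U_\nu(\gamma)=\theta_{(\nu,\cdot)\gamma}$. The Plancherel trace is $\Tr(x)\I=\int\theta_s(x)\,ds$.

Let $\cZ_\Lambda=\Hom(\Lambda,F^\times)$ and write $z^\lambda$ for $z(\lambda)$. The cosets of $\Hom(\Lambda,L)$ in $\cZ_\Lambda$ will be called \emph{cells}. The operators $U_\lambda(\eta)$ with $\eta\in\widehat T$ commute. They give a normal embedding
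\[
Q\colon\{\text{bounded functions on $\cZ_\Lambda$ constant on cells}\}\longrightarrow\W(\Lambda),\qquad Q\bigl(\eta(z^\lambda)\bigr)=U_\lambda(\eta).
\]
We normalize the Haar measure of $\Gamma$ so that $\Tr Q(f)=\int f\,d^\times z$. We write $|\lambda|$ for the positive operator $Q(|z^\lambda|)$ and $\Tr_\lambda$ for the n.s.f.~weight $\Tr(|\lambda|\,\cdot\,)$.

Suppose now that $\Lambda$ is unimodular, with symplectic basis $\sa_k,\sbb_k$, so that $(\sa_k,\sbb_k)=1$. Let $H_\Lambda$ be the Hilbert space spanned by unit vectors $\xi_z$, $z\in\cZ_\Lambda$. Vectors from different cells are orthogonal, and within a cell
\begin{equation}\label{phase}
\xi_{zu}=\prod_k\bb(u^{\sa_k},z^{\sbb_k})\,\bb(z^{\sa_k},u^{\sbb_k})^{-1}\,\xi_z,\qquad u\in\Hom(\Lambda,L).
\end{equation}
The scalar does not depend on the symplectic basis. The formula
\[
U_\lambda(x,\eta)\xi_z=\eta(z^\lambda)\,\xi_{z'},\qquad (z')^\nu=z^\nu x^{(\nu,\lambda)},
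\]
respects \eqref{phase} and the commutation relations. These operators generate all diagonal operators and permute the cells transitively. By the Stone--von Neumann theorem we get $\W(\Lambda)=\mathrm{B}(H_\Lambda)$; this is the lattice model of the Heisenberg representation.

Reversing the sign of the form replaces $H_\Lambda$ by its conjugate space. A bijection $\sigma\colon\cZ_\Lambda\to\cZ_{\Lambda'}$ defines a unitary $\xi_z\mapsto\xi_{\sigma z}$ if it comes from an isomorphism of lattices, or if it merely changes the signs of some coordinates.

\section{The quantum dilogarithm}\label{dilog}

For $x\in F\setminus\{0,-1\}$ put
\[
\kappa(x)^2=\min(1,|1+x|)=\frac{|1+x|}{\max(1,|x|)},\qquad A(x)=\kappa(x)\,\ee\bigl(S(x)\bigr).
\]
The symmetries of $D$ give
\begin{equation}\label{sym}
A\bigl(\tfrac1x\bigr)=\overline{A(x)},\qquad
A\bigl(\tfrac{-x}{1+x}\bigr)=\bigl|\tfrac1{1+x}\bigr|^{1/2}\,\overline{A(x)},\qquad
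A\bigl(\tfrac{-1}{1+x}\bigr)=\bigl|\tfrac x{1+x}\bigr|^{1/2}A(x).
\end{equation}
For $\lambda\in\Lambda$ define a bijection $\mu_\lambda$ of $\{z\in\cZ_\Lambda\mid z^\lambda\neq-1\}$ by $(\mu_\lambda z)^\nu=z^\nu(1+z^\lambda)^{(\lambda,\nu)}$.

\begin{theorem}\label{exist}
There is a function $\Phi\in\Linf(\Gamma)$ of modulus one with the following property. For every unimodular lattice $\Lambda$ and every primitive $\lambda\in\Lambda$,
\begin{equation}\label{matrix}
\is{\xi_{\mu_\lambda z}}{\Phi(\lambda)\xi_z}=A(z^\lambda),
\end{equation}
and the matrix entry of $\Phi(\lambda)$ vanishes for every pair of cells whose product misses the graph of $\mu_\lambda$.
\end{theorem}

\begin{proof}
Every primitive vector is the first vector of a symplectic basis. We may therefore take $\Lambda=\ZZ\sa\oplus\ZZ\sbb$ and $\lambda=\sa$, so that $z=(a,b)$ and $\mu_\sa z=(a,b(1+a))$.

\emph{The matrix is well defined.} Let $a'=au$ and $1+a'=(1+a)w$, where $u=1+\alpha$ and $w=1+\beta$ belong to $L$. By \eqref{phase} we need $A(a')=\bb(a,w)\bb(u,1+a)^{-1}A(a)$. Clearly $\kappa(a')=\kappa(a)$. Integrating \eqref{dS} term by term along $s\mapsto a+s(a'-a)$ gives
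\[
S(a')-S(a)=\tfrac12\bigl(\log a\log w-\log(1+a)\log u\bigr)+\sum_{k,l\geq1}\frac{(-1)^{k+l}}{2(k+l)}\Bigl(\frac1k-\frac1l\Bigr)\alpha^k\beta^l.
\]
The term with $k=l=1$ is zero. In the other terms the number $v(k+l)+\max(v(k),v(l))$ is a multiple of $v(p)$, and by \eqref{val} it is at most $(k+l-2)v(p)$. So the sum lies in $\pp^{2m}$, as required. Call the resulting matrix $\mathsf F$.

\emph{The columns are orthonormal.} The class $aL$ is preserved by $\mathsf F$, so we fix $a$. If $|1+a|\geq1$, then $\mathsf F\xi_{a,b}=A(a)\xi_{a,b(1+a)}$ with $|A(a)|=1$, and there is nothing to prove.

Let $|1+a|<1$ and put $\mathcal B=1+a+\pp^m\subset\pp$. From $S(y-1)=-\Li_2(y)-\frac12\log y\log(1-y)$ and \eqref{phase} we get
\[
\mathsf F\xi_{a,b}=\sum_{yL\subset\mathcal B}|y|^{1/2}\,\ee\bigl(-\Li_2(y)\bigr)\,\bb(a,y)^{-1}\,\xi_{a,by}.
\]
The class $yL$ occupies the proportion $|y|$ of $\mathcal B$, so this is a unit vector.

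Now let $s\notin L$, where by symmetry we may assume $|s|\leq1$. Then $\is{\mathsf F\xi_{a,bs}}{\mathsf F\xi_{a,b}}$ is a multiple of
\[
\int_{\mathcal B\cap s^{-1}\mathcal B}\ee\bigl(f(y)\bigr)\,dy,\qquad f(y)=\Li_2(y)-\Li_2(sy).
\]
The domain is either empty or equal to $\mathcal B$. In the latter case $(1-s)\mathcal B\subset\pp^m$. We have
\[
f'(y)=\frac{1-s}{1-y}\cdot\frac{\log(1+w)}{w},\qquad w=\frac{(1-s)y}{1-y}.
\]
Fix $y_0\in\mathcal B$. By \eqref{val} we have $|f'(y_0)|=|1-s|$, and $|f'|\leq|1-s|$ on the disc $v(y-y_0)\geq\frac12v(p)$ in $\CC_p$. Hence $f'(y_0+\delta)=\sum c_j\delta^j$ with $v(c_j)\geq v(1-s)-\frac j2v(p)$.

Let $J=(1-s)^{-1}\pp^{2m-1}$, which is contained in $\pp^m$. For $\delta\in J$ and $j\geq1$ we obtain
\[
v\Bigl(\frac{c_j\delta^{j+1}}{j+1}\Bigr)\geq2m-1+j\bigl(m-v(p)\bigr)\geq2m.
\]
Thus $\ee(f(y_0+\delta))=\ee(f(y_0))\,\ee(f'(y_0)\delta)$, and the last factor is a non-trivial character of $J$. The integral over every coset of $J$ in $\mathcal B$ is therefore zero.

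So $\mathsf F$ is an isometry. By \eqref{matrix} it commutes with $U_\sa(\Gamma)$, which generates a maximal abelian subalgebra. Hence $\mathsf F=\Phi(\sa)$ with $|\Phi|=1$.
\end{proof}

\begin{theorem}\label{pent}
The function $\Phi$ has the following properties:
\begin{enumerate}
\item\label{p1} $\Phi(\nu)\Phi(\lambda)=\Phi(\lambda)\Phi(\lambda+\nu)\Phi(\nu)$ whenever $(\lambda,\nu)=1$,
\item\label{p2} $\Phi(\gamma)\Phi(-\gamma)$ is a constant multiple of $\langle\gamma\rangle^{-1}$,
\item\label{p3} $\Phi(\gamma)=1$ if $|\gamma|\leq|\hbar|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Ad \eqref{p1}. Take $\lambda=\sa$ and $\nu=\sbb$. Both sides are unitary, so their columns are unit vectors. It is therefore enough to compare them at the entries where the left hand side is non-zero.

For $z=(a,b)$ put $P=1+a$, $R=1+b$ and $N=1+b+ab$. Then
\[
z':=\mu_\sbb\mu_\sa z=\mu_\sa\mu_{\sa+\sbb}\mu_\sbb z=(a/N,bP).
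\]
An entry of $\Phi(\sbb)\Phi(\sa)$ involves just one intermediate cell. Non-vanishing of the two factors amounts to conditions on different coordinates of a point of that cell, so one point satisfies both. Hence the non-zero entries are
\[
\is{\xi_{z'}}{\Phi(\sbb)\Phi(\sa)\xi_z}=A(a)A(bP).
\]
Fix such a $z$; after a small perturbation $R\neq0$. Call $\tilde z=(\tilde a,\tilde b)$ \emph{admissible} if $\tilde z$ and $\tilde z'$ lie in the cells of $z$ and $z'$.

On the right hand side the intermediate cells are those of $(a/r,b)$ and $(a/N,bN/r)$, with $rL\in T$. The corresponding term is non-zero exactly when
\[
r\in(L+bL)\cap(NL-abL)\cap P^{-1}(NL+aL).
\]
These three sets are balls with center $R$ and radii $q^{-m}\rho_k$, where
\[
\rho_1=\max(1,|b|),\qquad\rho_2=\max(|N|,|ab|),\qquad\rho_3=\max(|N|,|a|)/|P|.
\]
Let $\rho=\min_k\rho_k$, so that $\rho\geq|R|$, and let $\mathcal B$ be the smallest of the three balls.

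We claim that every class in $\mathcal B$ contains $1+\tilde b$ for some admissible $\tilde z$. If $\rho=|R|$, then $\mathcal B=RL$ and this is clear. Otherwise $|b|=1$ and $|N|=|a|$, so $\rho\leq\min(1,|a/P|)$. The points with
\[
|\tilde a-a|\leq q^{-m}\min(|a|,|P|),\qquad\tilde b=bP/(1+\tilde a)
\]
are admissible. Their coordinates $\tilde b$ fill the ball of radius $q^{-m}\min(1,|a/P|)$ around $b$, which proves the claim.

The ratio of a term on the right to the entry on the left does not depend on the basis vectors chosen in the cells. Computing it at a point $\tilde z$ as in the claim and using \eqref{five}, we find that it is positive. The modulus of the term is $|r|\,(|N|/\rho_1\rho_2\rho_3)^{1/2}$, and $\sum_{rL\subset\mathcal B}|r|=\rho$. Comparing with $\kappa(a)\kappa(bP)$, we are left with the identity
\[
\rho^2\max(1,|a|)\max(1,|bP|)=|P|\,\rho_1\rho_2\rho_3.
\]
Since $N=R+ab=PR-a$, we have $\rho_2=\max(|R|,|ab|)$ and $\rho_3=\max(|R|,|a/P|)$. There are three cases, and the identity holds in each:
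\begin{itemize}
\item[$\blacktriangleright$] if $|P|=1$, then $|a|\leq1$ and $\rho_2=\rho_3\leq\rho_1=\max(1,|bP|)$,
\item[$\blacktriangleright$] if $|P|>1$, then $|a|=|P|$ and $\rho_1=\rho_3\leq\rho_2=\max(1,|bP|)$,
\item[$\blacktriangleright$] if $|P|<1$, then $|a|=1$ and $\rho_1=\rho_2\leq\rho_3=\max(1,|bP|)/|P|$.
\end{itemize}

Ad \eqref{p2}. Let $\mathsf G\xi_{a,b}=\xi_{a,ab}$. By the first formula of \eqref{sym}, the operators $\Phi(\sa)$ and $\Phi(-\sa)^*\mathsf G$ have the same matrix. Conjugation by either $\mathsf G^*$ or $\langle\sa\rangle$ fixes $U_\sa$ and takes $U_\sbb$ to $U_{\sa+\sbb}$. So these two unitaries are proportional.

Ad \eqref{p3}. For $v(a)\geq2m$ we have $\Phi(\sa)\xi_{a,b}=\ee(\Li_2(-a))\xi_{a,b}=\xi_{a,b}$, by \eqref{phase} and \eqref{val}.
\end{proof}

\section{The quantum ``$ax+b$'' group over $F$}\label{axb}

Let $\Lambda=\ZZ\sa\oplus\ZZ\sbb$ and $H=H_\Lambda$. We indicate legs by subscripts. Let $\iota$ be the monomial map $\sa\mapsto\sa_1+\sa_2$, $\sbb\mapsto\sbb_1$. Put $X=\sa_1+\sbb_2-\sbb_1$ and
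\begin{equation}\label{rankone}
\Delta(x)=\Phi(X)^*\iota(x)\Phi(X),\qquad x\in\mathrm{B}(H).
\end{equation}
Coassociativity of $\Delta$ will be a special case of Proposition \ref{coh}. Here we find the Haar weights.

\begin{proposition}\label{haarone}
The weight $\Tr_\sbb$ is right invariant and the weight $\Tr_{\sbb-\sa}$ is left invariant for \eqref{rankone}.
\end{proposition}

\begin{proof}
We have $\Delta(x)=V^*(x\tens\I)V$, where $V$ is $\Phi(X)$ followed by the unitary of the symplectic map $(a_1,b_1,a_2,b_2)\mapsto(a_1a_2,b_1,a_2,b_2/b_1)$. Write $\xi_k=\xi_{a_k,b_k}$. The matrix of $V$ is supported on the set
\begin{equation}\label{graph}
a_3=a_1a_2,\qquad b_3=b_1+a_1b_2,\qquad a_4=a_2b_1/b_3,\qquad b_4=b_2/b_3,
\end{equation}
and on this set $\is{\xi_3\tens\xi_4}{V(\xi_1\tens\xi_2)}=A(a_1b_2/b_1)$. Define matrices $V'$ and $V''$ by
\begin{align*}
\is{\xi_1\tens\bar\xi_4}{V'(\bar\xi_2\tens\xi_3)}&=|b_1/b_3|^{1/2}\;\overline{\is{\xi_3\tens\xi_4}{V(\xi_1\tens\xi_2)}},\\
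\is{\bar\xi_2\tens\xi_4}{V''(\xi_1\tens\bar\xi_3)}&=|a_3b_2/a_2b_3|^{1/2}\is{\xi_3\tens\xi_4}{V(\xi_1\tens\xi_2)}.
\end{align*}
By \eqref{sym} their entries on \eqref{graph} are $A(y')$ and $A(y'')$, where $y'=-a_3b_2/(a_2b_3)$ and $y''=-b_1/b_3$. We will show that both are unitary. The form is reversed on the legs carrying a bar.

As a map from legs $2,3$ to legs $1,4$, the relation \eqref{graph} first multiplies all four coordinates by $1+y'$ and then applies
\[
(a_2,b_2,a_3,b_3)\longmapsto(a_3/a_2,\;b_3,\;a_2,\;b_2/b_3).
\]
As a map from legs $1,3$ to legs $2,4$, it first divides $a_1$ and $a_3$ by $1+y''$ and then applies
\[
(a_1,b_1,a_3,b_3)\longmapsto\bigl(a_3/a_1,\;b_3/a_1,\;a_3b_1/(a_1b_3),\;1/a_1\bigr).
\]
Both displayed maps are symplectic. Up to conjugation by $b_3\mapsto-b_3$, the first steps are the maps $\mu_Y$ for $Y=\sa_3+\sbb_2-\sa_2-\sbb_3$ and $Y=\sbb_1-\sbb_3$ respectively. By Theorem \ref{exist}, $V'$ and $V''$ are unitary.

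We may rescale $\Tr$ to the usual trace. Let $x=|\zeta)(\zeta|$ with $\zeta$ in the domain of $|\sbb|^{1/2}$, and let $\eta\in H$. Summing over cells,
\[
\Tr_\sbb\bigl((\id\tens\omega_\eta)\Delta(x)\bigr)=\sum_{\xi_1,\xi_4}|b_1|\,\bigl|\is{\zeta\tens\xi_4}{V(\xi_1\tens\eta)}\bigr|^2
=\bigl\|V'(\bar\eta\tens|\sbb|^{1/2}\zeta)\bigr\|^2=\|\eta\|^2\Tr_\sbb(x).
\]
Every positive element of finite weight is a sum of such $x$, so $\Tr_\sbb$ is right invariant. The same computation with $V''$ gives left invariance of $\Tr_{\sbb-\sa}$.
\end{proof}

\section{Quantum Borel groups}\label{borelSect}

Let $(c_{ij})_{i,j\in I}$ be a Cartan matrix of type $A$, $D$ or $E$, with simple roots $\alpha_i$, simple reflections $s_i$ and Weyl group $W$. Orient the Dynkin diagram. Put $E_{ii}=1$, $E_{ij}=-1$ for an arrow $i\to j$, and $E_{ij}=0$ otherwise. Then $E_{ij}+E_{ji}=c_{ij}$ and $\det E=1$.

For a word $\bi=(i_1,\dots,i_r)$ in $I$ let $\Lambda_\bi$ be the lattice with basis $\sa_j$ ($j\in I$), $\st_1,\dots,\st_r$ and form
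\[
(\sa_i,\sa_j)=0,\qquad(\sa_j,\st_k)=E_{j\,i_k},\qquad(\st_l,\st_k)=E_{i_li_k}\quad(l>k).
\]
Put $M_\bi=\W(\Lambda_\bi)$. We regard $M_{\bi\bj}$ as a subalgebra of $M_\bi\vtens M_\bj$ by means of
\begin{equation}\label{concat}
\sa_j\mapsto\sa_j\oplus\sa_j,\qquad\st_k\mapsto\st_k\oplus0\quad(k\leq r),\qquad\st_{r+l}\mapsto\sa_{j_l}\oplus\st_l.
\end{equation}

We use three \emph{moves} on words. A move from $\bi$ to $\bj$ comes with a normal embedding $M_\bi\to M_\bj$. In describing it we number the affected positions $1,2,3$; the other basis vectors are left unchanged.
\begin{itemize}
\item[$\blacktriangleright$] \emph{Commutation} $ij\to ji$, for $c_{ij}=0$: exchange $\st_1$ and $\st_2$.
\item[$\blacktriangleright$] \emph{Splitting} $i\to ii$: apply $\st_1\mapsto\st_1$ and then $\Ad\Phi(X)^*$, where $X=\st_2-\st_1$.
\item[$\blacktriangleright$] \emph{Braiding} $jij\to iji$, for $c_{ij}=-1$: apply $(\st_1,\st_2,\st_3)\mapsto(\st_2+X,\st_1,\st_2)$ and then $\Ad\Phi(X)^*$, where $X=\st_3-\st_1$.
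\end{itemize}
The linear maps preserve the form; for braiding this uses $E_{ij}+E_{ji}=-1$. The vector $X$ is orthogonal to all unaffected basis vectors. Under \eqref{concat}, a move $\alpha$ performed on a subword is the restriction of $\id\tens\alpha\tens\id$.

For $i\in I$ and $\gamma\in\Gamma$ put
\[
\cE_i(\gamma)=\prod_{k\colon i_k=i}\Phi(\st_k+\gamma)\in M_\bi,
\]
with larger $k$ further to the left.

\begin{lemma}\label{gen}
\noindent\begin{enumerate}
\item\label{g1} Every move takes $\cE_i(\gamma)$ to $\cE_i(\gamma)$ and $U_{\sa_i}(\gamma)$ to $U_{\sa_i}(\gamma)$.
\item\label{g2} These elements generate $M_\bi$ if $\bi$ is a reduced word in at most two distinct letters, or a reduced word for the longest element of a standard parabolic subgroup of rank three.
\end{enumerate}
\end{lemma}

\begin{proof}
Ad \eqref{g1}. Moves commute with the dual automorphism which shifts every $\st_k$ by $\gamma$, so we may take $\gamma=0$. For splitting and braiding we have $(X,\st_1)=1$. For braiding we also have $(\st_2,X)=1$. Theorem \ref{pent}\eqref{p1} then gives the required identities
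\[
\Phi(X)^*\Phi(\st_1)\Phi(X)=\Phi(\st_1+X)\Phi(\st_1),\qquad\Phi(X)^*\Phi(\st_2)\Phi(\st_2+X)\Phi(X)=\Phi(\st_2).
\]

Ad \eqref{g2}. By Theorem \ref{pent}\eqref{p2} the function $\Phi$ has no non-zero period. Hence its translates generate $\Linf(\Gamma)$. Let $N$ be the algebra generated by the elements in question. If the letter $i_k$ occurs only once, it follows that $U_{\st_k}(\Gamma)\subset N$.

Suppose next that between any two consecutive occurrences of $i$ there is a position $l$ with $c_{ii_l}=-1$ and $U_{\st_l}(\Gamma)\subset N$. Among the $\st_k$ with $i_k=i$, the automorphism $\Ad U_{\st_l}(\gamma)$ shifts those with $k<l$ and those with $k>l$ by amounts differing by $\gamma$. Therefore $N$ contains $\prod_{i_k=i}\Phi(\st_k+\gamma_k)$ for arbitrary $\gamma_k$. Let all but one of the $|\gamma_k|$ tend to $0$. By Theorem \ref{pent}\eqref{p3} we obtain each single factor as a strong limit, so $U_{\st_k}(\Gamma)\subset N$ whenever $i_k=i$.

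By \eqref{g1} it suffices to treat one reduced word for each element of $W$. The two observations cover the words $i$, $ij$, $iji$, $ijk$, $ijik$ and, in type $A_3$, the word $121321$.
\end{proof}

\begin{proposition}\label{coh}
Any two sequences of moves from a reduced word $\bi$ to a word $\bj$ give the same map $M_\bi\to M_\bj$.
\end{proposition}

\begin{proof}
For the words $\bi$ listed in Lemma \ref{gen}\eqref{g2} this follows from that lemma.

Suppose next that $\bj$ is reduced. By a theorem of Tits (\cite[Theorems 2.11 and 2.17]{Ron}), the graph of reduced words of an element of $W$ is connected, and its loops are generated by three kinds: a move followed by its reverse, squares of disjoint moves, and loops inside a subword representing the longest element of a rank three parabolic subgroup. All of these give the identity map. We may thus identify the algebras attached to all reduced words of $w\in W$ and call the result $M_w$.

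For an arbitrary word define $w(\bj)\in W$ recursively: $w(\emptyset)=1$, and $w(i\bj)$ is the longer of $w(\bj)$ and $s_iw(\bj)$. This Demazure product is preserved by moves. Define $k_\bj\colon M_{w(\bj)}\to M_\bj$ by $k_\emptyset=\id$ and $k_{i\bj}=(\id\tens k_\bj)\circ\alpha$. Here $\alpha$ is the identity if $w(i\bj)\neq w(\bj)$. Otherwise $\alpha$ splits the first letter of a reduced word $i\bu$ for $w(\bj)$. The choice of $\bu$ is irrelevant, because moves inside $\bu$ commute with this splitting. For reduced $\bj$ the map $k_\bj$ is the identity. So it remains to prove that every move $\bj\to\bj'$ takes $k_\bj$ to $k_{\bj'}$.

By induction on the length we may assume that the move involves the first letter. Then $\bj=\bk\bj''$ and $\bj'=\bk'\bj''$, where $\bk$ and $\bk'$ are words in a set $J$ of at most two letters. Write $w(\bj'')=uw'$ with $u\in W_J$ and $w'$ minimal in $W_Jw'$. Choose reduced words $\bu$ and $\bw'$ for them. Lengths add when $w'$ is multiplied on the left by an element of $W_J$, so
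\[
k_\bj=(\id\tens k_{\bj''})\circ(k_{\bk\bu}\tens\id_{M_{\bw'}}),
\]
and likewise for $\bj'$. The assertion is thereby reduced to words in $J$, for which it is already known.
\end{proof}

Fix a reduced word $\bw=(i_1,\dots,i_N)$ for the longest element of $W$ and put $M=M_\bw$. Moves give a canonical map
\[
\Delta\colon M\longrightarrow M_{\bw\bw}\subset M\vtens M.
\]
Let $n_k$ be the height of the root $s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$, and put
\[
\sr=\sum_kn_k\st_k,\qquad\sd=\sum_kn_k\sa_{i_k}.
\]
We have $n_1=n_N=1$. If $\rho$ is the Weyl vector, then $s_{i_k}\cdots s_{i_1}\rho=\rho-\sum_{l\leq k}n_l\alpha_{i_l}$. It follows that
\begin{equation}\label{rd}
\sum_kn_k\alpha_{i_k}=2\rho,\qquad(\sr-\sd,\st_k)=-n_k-\sum_{l<k}n_lc_{i_li_k}=-1.
\end{equation}

\begin{theorem}\label{borel}
The pair $\BB=(M,\Delta)$ is a locally compact quantum group. Its right Haar weight is $\psi=\Tr_\sr$ and its left Haar weight is $\varphi=\Tr_{\sr-\sd}$.
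\end{theorem}

\begin{proof}
Both $(\Delta\tens\id)\Delta$ and $(\id\tens\Delta)\Delta$ are sequences of moves from $\bw$ to $\bw\bw\bw$. So $\Delta$ is coassociative by Proposition \ref{coh}. The same applies to the splitting $\Delta_i\colon M_i\to M_i\vtens M_i$ of a one letter word.

The vectors $\sa_j-E_{ji}\sa_i$, $j\neq i$, span the radical of $\Lambda_i$. Hence $(M_i,\Delta_i)$ is the product of \eqref{rankone} with the abelian group $\Gamma^{I\setminus\{i\}}$. By Proposition \ref{haarone} it is a locally compact quantum group, with Haar weights $\psi_i=\Tr_{\st_1}$ and $\varphi_i=\Tr_{\st_1-\sa_i}$.

The weights $\psi$ and $\varphi$ do not depend on the choice of $\bw$. Indeed, the heights at the three positions of a braiding have the form $(n,n+n',n')$, and the move reverses them. So its linear part takes $\sr$ to $\sr$ and $\sd$ to $\sd$. Moreover $(\sr,X)=(\sd,X)=0$ by \eqref{rd}, so $\Phi(X)$ commutes with both densities.

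Let $\beta_i\colon M\to M_{\bw i}\subset M\vtens M_i$ be the map given by moves. By Proposition \ref{coh}, $\Delta$ is an iterated composition of the maps $\beta_{i_k}$. By Lemma \ref{comp} it suffices to show that $\psi$ is invariant for each $\beta_i$. Choose $\bw=\bw'i$. Then $M\subset M_{\bw'}\vtens M_i$, and $\beta_i$ is the restriction of $\id\tens\Delta_i$. Let $x\in M^+$ and let $\omega$ be a normal state of $M_i$. The element $y=(\id\tens\omega)\beta_i(x)\in M^+$ satisfies
\[
(\id\tens\psi_i)(y)=(\id\tens\psi_i)(x).
\]
It remains to see that for $y\in M^+$ the number $\psi(y)$ depends only on $(\id\tens\psi_i)(y)$.

Since $n_N=1$, we have $|\sr|=h\tens|\st_1|$ for a positive operator $h$ with pure point spectrum. Let $p_r$ and $p'_s$ be the eigenprojections of $|\sr|$ and $h$. In the extended positive cone,
\begin{equation}\label{slice}
\sum_rr\,(\id\tens\Tr)(p_ryp_r)=\sum_ss\,p_s'\,(\id\tens\psi_i)(y)\,p_s'.
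\end{equation}
The projection $\Lambda_\bw\to\Lambda_i$ coming from \eqref{concat} is onto. So $\Hom(\Lambda_i,\Gamma)$ is a direct summand of $\Hom(\Lambda_\bw,\Gamma)$, and integrating the dual action over it gives $\id\tens\Tr$. Consequently $\psi(y)=\sum_rr\Tr(p_ryp_r)$ is obtained by integrating \eqref{slice} over a complementary summand. This proves right invariance.

For left invariance choose $\bw=i\bw'$. By \eqref{concat} and $n_1=1$ we have $|\sr-\sd|=|\st_1-\sa_i|\tens h$ for a suitable $h$. The same argument applies with $\varphi_i\tens\id$.
\end{proof}

For $s\in\Gamma^I$ let $r_s$ be the dual automorphism which shifts each $\sa_j$ by $s_j$ and fixes the $\st_k$. Let $l_s$ shift each $\sa_j$ by $s_j$ and each $\st_k$ by $s_{i_k}$. Both commute with moves, so \eqref{concat} gives
\begin{equation}\label{transl}
\Delta r_s=(\id\tens r_s)\Delta,\qquad\Delta l_s=(l_s\tens\id)\Delta,\qquad(r_s\tens\id)\Delta=(\id\tens l_s)\Delta.
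\end{equation}

\section{Semisimple quantum groups}\label{ssSect}

Repeat the construction of Section \ref{borelSect} with the transposed matrix $E^\top$, and mark the resulting objects with primes. Let $\Delta^-$ be the opposite of $\Delta'$. In $M_\bi\vtens M'_\bj$ define
\[
K=\prod_{j,l\in I}\chi(\sa_j,\sa_l')^{-(E^{-1})_{lj}},\qquad Z_{\bi,\bj}=K\prod_{(k,l)\colon i_k=j_l}\Phi(\st_k+\st_l'),
\]
where the pairs $(k,l)$ are taken in decreasing lexicographic order. By the commutation relations, $\Ad K^*$ is the monomial map fixing $\sa_j$ and $\sa'_j$ with
\begin{equation}\label{K}
\st_k\mapsto\st_k+\sa'_{i_k},\qquad\st'_l\mapsto\st'_l+\sa_{j_l}.
\end{equation}

\begin{lemma}\label{bichar}
The unitary $Z=Z_{\bw,\bw}$ satisfies
\[
(\Delta\tens\id)Z=Z_{23}Z_{13},\qquad(\id\tens\Delta^-)Z=Z_{12}Z_{13},\qquad\varphi\tens\varphi'=(\psi\tens\psi')\circ\Ad Z^*.
\]
\end{lemma}

\begin{proof}
If $k>k'$ and $l<l'$, the vectors attached to the pairs $(k,l)$ and $(k',l')$ are orthogonal. So the two lexicographic orders give the same product, and
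\[
Z_{\bi,\bj}=K\prod_l\cE_{j_l}(\st_l')=K\prod_k\cE'_{i_k}(\st_k).
\]
By Lemma \ref{gen}\eqref{g1}, these unitaries are carried to one another by moves in either word. Next, \eqref{concat} and \eqref{K} give $Z_{\bi\bk,\bj}=(Z_{\bk,\bj})_{23}(Z_{\bi,\bj})_{13}$, and similarly in the second word. This proves the first two formulas.

If $i_k=i_l=i$, then \eqref{rd} gives $(\sr+\sr',\st_k+\st_l')=2\rho(\alpha_i^\vee)-2=0$. Together with \eqref{K} this shows that $Z^*|\sr-\sd+\sr'-\sd'|Z=|\sr+\sr'|$, which is the third formula.
\end{proof}

Put $M_D=M\vtens M'$. With $\sigma_{23}$ denoting the flip of the middle legs, define
\[
\Delta_D=\Ad Z_{32}^*\circ\sigma_{23}\circ(\Delta\tens\Delta^-).
\]
This is a generalized quantum double in the sense of \cite{BV}. Let $\Lambda_G\subset\Lambda_\bw\oplus\Lambda'_\bw$ be spanned by all $\st_k$, $\st_l'$ and $\sa_j+\sa_j'$. Its rank is $\dim G$, and it contains $\lambda_G=\sr+\sr'-\sd-\sd'$.

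\begin{theorem}\label{main}
The map $\Delta_D$ restricts to a comultiplication $\Delta_\GG$ on $M_G=\W(\Lambda_G)$. The pair $\GG=(M_G,\Delta_\GG)$ is a unimodular locally compact quantum group with Haar weight $\Tr_{\lambda_G}$.
\end{theorem}

\begin{proof}
By Lemma \ref{bichar}, both iterates of $\Delta_D$ are obtained from the iterated tensor product comultiplication by applying $\Ad(Z_{52}Z_{32}Z_{54})^*$. So $\Delta_D$ is coassociative.

Let $\varphi_D=\varphi\tens\varphi'$. We have $\Delta_D=(\id\tens\alpha_-)\alpha_+=(\beta_+\tens\id)\beta_-$, where $\alpha_+=\Delta\tens\id$, $\beta_-=\id\tens\Delta^-$ and, by Lemma \ref{bichar},
\begin{align*}
\alpha_-&=\Ad Z_{21}^*\circ\sigma_{12}(\id\tens\Delta^-)=\Ad Z_{23}\circ\sigma_{12}(\id\tens\Delta^-)\circ\Ad Z^*,\\
\beta_+&=\Ad Z_{32}^*\circ\sigma_{23}(\Delta\tens\id)=\Ad Z_{12}\circ\sigma_{23}(\Delta\tens\id)\circ\Ad Z^*.
\end{align*}
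For $\Delta^-$ the weight $\varphi'$ is right invariant and $\psi'$ is left invariant. Thus $\varphi_D$ is invariant for $\alpha_+$ and $\beta_-$. Since $\varphi_D=(\psi\tens\psi')\circ\Ad Z^*$, it is also invariant for $\alpha_-$ and $\beta_+$. By Lemma \ref{comp} it is left and right invariant for $\Delta_D$.

We now divide by a central torus. The algebra $M_G$ is the fixed point algebra of the dual automorphisms $\zeta_s=r_s\tens r'_{-s}$, $s\in\Gamma^I$. Both $r_s$ and $r'_s$ fix the factors $\Phi(\st_k+\st'_l)$, so \eqref{K} gives
\[
\Ad Z^*\circ\zeta_s=(\id\tens r'_{-s})\circ\Ad Z^*\circ(l_s\tens\id)=(r_s\tens\id)\circ\Ad Z^*\circ(\id\tens l'_{-s}).
\]
Combining this with \eqref{transl} we obtain
\begin{equation}\label{central}
\Delta_D\zeta_s=(\zeta_s\tens\id)\Delta_D=(\id\tens\zeta_s)\Delta_D.
\end{equation}
In particular $\Delta_D(M_G)\subset M_G\vtens M_G$.

Let $\mathcal T=\int\zeta_s\,ds$. Then $\varphi_D=\Tr_{\lambda_G}\circ\mathcal T$. Every $x\in M_G^+$ equals $\mathcal T(y)$ for $y=x^{1/2}f\bigl((\sa_j)_j\bigr)x^{1/2}$, where $f$ is a bounded probability density on $\Gamma^I$. If $x$ has finite weight and $\omega$ is a normal state, then by \eqref{central}
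\[
\Tr_{\lambda_G}\bigl((\omega\tens\id)\Delta_D(x)\bigr)=\varphi_D\bigl((\omega\tens\id)\Delta_D(y)\bigr)=\varphi_D(y)=\Tr_{\lambda_G}(x).
\]
Right invariance follows in the same way.
\end{proof}

\section{The classical limit}\label{limitSect}

Let $G$ be the split adjoint group with Cartan matrix $(c_{ij})$. Let $x_i$ and $y_i$ be the positive and negative simple root subgroups of a pinning, and let $B$ be the positive Borel subgroup. We map $\cZ_{\Lambda_\bw}$ to $B(F)$ and $\cZ_{\Lambda_G}$ to $G(F)$ by
\[
z\mapsto x_{i_1}(z^{\st_1})\cdots x_{i_N}(z^{\st_N})\,h,\qquad
z\mapsto x_{i_1}(z^{\st_1})\cdots x_{i_N}(z^{\st_N})\,h\,y_{i_N}(z^{\st'_N})\cdots y_{i_1}(z^{\st'_1}).
\]
Here $h$ is the element of the torus with $\alpha_j(h)=z^{\sa_j}$ in the first case and $\alpha_j(h)=z^{\sa_j+\sa_j'}$ in the second. Both maps are open embeddings of varieties (\cite[Theorem 1.2]{FZ}).

From now on $(\GG_*,G_*)$ stands for either $(\BB,B(F))$ or $(\GG,G(F))$, and $G^\circ\subset G_*$ is the image of the corresponding map. We write $\Delta$, $\varphi$ and $\psi$ for the comultiplication and the Haar weights of $\GG_*$. A locally constant compactly supported function $f\in\C_c^\infty(G^\circ)$ is constant on cells once $\hbar$ is small. Then $Q(f)\in\Linf(\GG_*)$ is defined, and $Q$ respects products and adjoints.

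\begin{theorem}\label{limit}
\noindent\begin{enumerate}
\item\label{l1} The numbers $\varphi(Q(f))$ and $\psi(Q(f))$ are the integrals of $f$ with respect to a fixed left and a fixed right Haar measure of $G_*$.
\item\label{l2} There is a non-empty Zariski open set $O\subset G^\circ\times G^\circ$, mapped into $G^\circ$ by the multiplication $\mathbf m$, with the following property. For all $f\in\C_c^\infty(G^\circ)$ and $k\in\C_c^\infty(O)$,
\[
\Delta\bigl(Q(f)\bigr)\,Q(k)=Q\bigl((f\circ\mathbf m)\,k\bigr)\qquad\text{for all sufficiently small }\hbar.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Ad \eqref{l2}. Consider a family of maps $\alpha\colon\W(\Lambda)\to\W(\Lambda')$ indexed by $\hbar$. Say that it \emph{covers} a rational map $\mathbf a$ on an open set $O\subset\cZ_{\Lambda'}$ if $\alpha(Q(f))Q(k)=Q((f\circ\mathbf a)k)$ for small $\hbar$. Here $k\in\C_c^\infty(O)$, and $f$ is any bounded function on $\cZ_\Lambda$ invariant under an open subgroup. Coverings can be composed: insert the indicator of a compact open set containing the image of the support of $k$.

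A monomial map covers the dual map of tori. The map $\Ad\Phi(X)^*$ covers $\mu_X$ on $\{z^X\neq-1\}$. To see this, embed $\Lambda$ as a direct summand of a unimodular lattice. Theorem \ref{exist} then gives $\Phi(X)Q(1_C)\Phi(X)^*=Q(1_{\mu_XC})$ whenever $C\subset\{z^X\neq-1\}$ and both $C$ and $\mu_XC$ are unions of cells.

Our comultiplications are compositions of maps of these two kinds, so we only have to identify the rational maps they cover. The map \eqref{concat} expresses $hx_j(t)=x_j(\alpha_j(h)t)h$. The moves express the commutation of $x_i$ with $x_j$ for $c_{ij}=0$ and the relations
\[
x_i(t_1)x_i(t_2)=x_i(t_1+t_2),\qquad
x_i(t_1)x_j(t_2)x_i(t_3)=x_j\bigl(\tfrac{t_2t_3}{t_1+t_3}\bigr)x_i(t_1+t_3)x_j\bigl(\tfrac{t_1t_2}{t_1+t_3}\bigr).
\]
This settles the case of $\BB$. In the same way $\Delta^-$ covers the multiplication of the opposite Borel subgroup.

For one letter words, $\Ad Z_{i,j}^*$ covers the change of coordinates in the identity
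\[
h'y_j(t')\,x_i(t)h=x_i\bigl(\alpha_i(h')t/u\bigr)\;hh'\alpha_i^\vee(u)^{-1}\;y_j\bigl(\alpha_j(h)t'/u\bigr),\qquad u=1+\delta_{ij}tt'.
\]
The factorization of $Z_{\bi\bk,\bj}$ in the proof of Lemma \ref{bichar} is valid for the rational maps as well. So $\Ad Z^*$ covers a map which rewrites a product $b_-b_+$ in the order $\tilde b_+\tilde b_-$. Hence $\Delta_D$ covers, on a non-empty Zariski open set, a lift of the multiplication of $G$. Let $O$ be the image of that set in $G^\circ\times G^\circ$. The automorphisms $\zeta_s\tens\zeta_{s'}$ fix $\Delta(Q(f))$, and they permute transitively the cells lying over a given cell of $G^\circ\times G^\circ$. The identity therefore descends to $O$.

Ad \eqref{l1}. We have $\Tr_\lambda(Q(f))=\int f\,|z^\lambda|\,d^\times z$. The measure $|z^\sr|\prod_kd^\times z^{\st_k}$ on the unipotent radical does not depend on $\bw$, because each $\mu_X$ preserves $d^\times z$ and $z^\sr$. Since $n_1=1$, it is invariant under left translation by $x_{i_1}(F)$, and $i_1$ is arbitrary. So it is a Haar measure. By \eqref{rd} the remaining factor in $|z^{\sr-\sd}|$ and in $|z^{\lambda_G}|$ is $|2\rho(h)|^{-1}$. We obtain the usual formulas for Haar measure on $B(F)$ and on the big cell of $G(F)$.
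\end{proof}

\begin{remark}
The direction of the deformation can be read off from the generators. For $s\in F$ with $v(\hbar s)>v(p)$ put $x=\exp(\hbar s)$ and $V_\lambda(s)=U_\lambda(x,\bb(x,\cdot))$. If $v(s)\geq-m$, this operator is $Q\bigl(\ee_0(s\log z^\lambda)\bigr)$. In general
\[
V_\lambda(s)V_\nu(s')=\ee_0\bigl(\hbar ss'(\lambda,\nu)\bigr)V_\nu(s')V_\lambda(s).
\]
This is the Weyl quantization of the bracket $\{z^\lambda,z^\nu\}=(\lambda,\nu)z^\lambda z^\nu$. The maps occurring in the proof of Theorem \ref{limit} are Poisson, so the bracket is multiplicative.

On the ``$ax+b$'' group it reads $\{a,b\}=ab$. In general its cobracket on the Chevalley generators is $e_i\mapsto(\frac12\alpha_i^\vee+\eta_i)\wedge e_i$ and $f_i\mapsto(\frac12\alpha_i^\vee-\eta_i)\wedge f_i$, where $\alpha_j(\eta_i)=\frac12(E_{ji}-E_{ij})$. This is the Drinfeld--Jimbo structure with the Cartan twist mentioned in Section \ref{intro}.
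\end{remark}

\section{Co-compact embeddable homogeneous spaces}\label{homSect}

\begin{example}
We have $\Delta_D(M\tens\I)\subset M_D\vtens(M\tens\I)$. Hence $\W(\bigoplus_k\ZZ\st_k)=M_G\cap(M\tens\I)$ defines an embeddable $\W$-quantum $\GG$-space. Its coordinates are those of the open cell of the flag variety of $G$ over $F$.
\end{example}

We turn to quotients by compact open subgroups, using two results of \cite{KS}. Let $\mathsf A\subset\C_0(\GG_*)$ be a non-degenerate $\C^*$-subalgebra such that $(\C_0(\GG_*)\tens\I)\Delta(\mathsf A)$ spans a dense subspace of $\C_0(\GG_*)\tens\mathsf A$. By \cite[Proposition 5.1]{KS}, $\mathsf A$ and its strong closure form a co-compact embeddable quantum homogeneous space. By \cite[Theorem 5.4]{KS}, if such a space is a quotient $\GG_*/\HH$, then $\HH$ is compact.

Choose $h\in G_*$ for which the Zariski open set
\[
G'=\bigl\{g\in G_*\bigm|(g,h)\in O,\ (gh,h^{-1})\in O\bigr\}
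\]
is non-empty. For a compact open set $Y\subset G^\circ$ write $P_Y=Q(1_Y)$.

\begin{theorem}\label{homog}
Let $C\subset G'$ be compact and non-empty, and let $K\subset G_*$ be a sufficiently small compact open subgroup. For all sufficiently small $\hbar$ there is a co-compact embeddable quantum homogeneous space $\XX_K$ for $\GG_*$ such that
\begin{enumerate}
\item\label{h1} $P_{gK}$ is a minimal projection of $\Linf(\XX_K)$ for every $g\in C$,
\item\label{h2} $\XX_K$ is not of quotient type.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $K$ so small that $CK\times Kh$ and $CKh\times h^{-1}K$ are contained in $O$. Only finitely many cosets $gK$ with $g\in C$ occur. Let $(P_1,P_2,P_3)$ be either of the triples
\[
(P_{gK},P_{Kh},P_{gKh}),\qquad(P_{gKh},P_{h^{-1}K},P_{gK}).
\]
By Theorem \ref{limit}, for small $\hbar$ we have
\[
\Delta(P_3)\geq P_1\tens P_2,\qquad\psi(P_1)=\psi(P_3)<\infty,\qquad\varphi(P_2)=\varphi(P_3)<\infty.
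\]
Apply the faithful maps $\psi\tens\id$ and $\id\tens\varphi$ to the projection $\Delta(P_3)-P_1\tens P_2$. The results are multiples of $\I-P_2$ and $\I-P_1$ respectively. Therefore
\begin{equation}\label{exact}
\Delta(P_3)(\I\tens P_2)=P_1\tens P_2=\Delta(P_3)(P_1\tens\I).
\end{equation}

For a normal state $\nu$ put $T_\nu=(\id\tens\nu)\Delta$. Let $\omega_Y=\varphi(P_Y\cdot P_Y)/\varphi(P_Y)$ and $\nu=\omega_{Kh}*\omega_{h^{-1}K}$. By \eqref{exact},
\[
T_\nu(P_{gK})=T_{\omega_{Kh}}(P_{gKh})=P_{gK}\qquad(g\in C).
\]
Let $\omega\in\C_0(\GG_*)^*$ be a weak${}^*$ cluster point of the Ces\`aro means of the powers $\nu^{*n}$. Then $\nu*\omega=\omega=\omega*\omega$. In particular $\omega$ is normal, since the normal functionals form an ideal. The vector of $P_{gK}$ in the GNS space of $\psi$ is fixed by $\nu$ in the right regular representation. It is then fixed by $\omega$, because the coefficients of this representation lie in $\C_0(\GG_*)$. So $\omega$ is an idempotent state, and $T_\omega(P_{gK})=P_{gK}$.

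The map $T_\omega$ is a normal unital completely positive idempotent. It preserves $\psi$, so it is faithful. Hence it is a conditional expectation onto a von Neumann subalgebra, which we call $\Linf(\XX_K)$. We have $\Delta T_\omega=(\id\tens T_\omega)\Delta$. Together with the density conditions in $\C_0(\GG_*)$, this shows that $\mathsf A=T_\omega(\C_0(\GG_*))$ satisfies the hypotheses recalled above. So $\XX_K$ is a co-compact embeddable quantum homogeneous space.

Ad \eqref{h1}. Let $x\in\Linf(\XX_K)^+$. Then $x=T_\nu(x)=T_{\omega_{Kh}}(y)$ for some $y\geq0$. Using \eqref{exact} for the first triple, we get
\[
\varphi(P_2)\,P_1xP_1=(\id\tens\varphi)\bigl((P_1\tens\I)\Delta(P_3yP_3)(P_1\tens\I)\bigr)=\varphi(P_3yP_3)\,P_1.
\]
Thus $P_1=P_{gK}$ is minimal.

Ad \eqref{h2}. Let $e$ be the support of $\omega$. From $T_\omega(P_{gK})=P_{gK}$ we get $\Delta(P_{gK})\geq P_{gK}\tens e$. Hence $0<\varphi(e)\leq\varphi(P_{gK})<\infty$.

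Suppose that $\XX_K=\GG_*/\HH$. Then $\HH$ is compact, and averaging over $\HH$ is a $\psi$-preserving conditional expectation onto $\Linf(\XX_K)$. Such an expectation is unique, so it equals $T_\omega$. Thus the pull-back of $\omega$ to the universal $\C^*$-algebra of $\GG_*$ is that of the Haar state of $\HH$. The GNS vector of a Haar state is separating for the von Neumann algebra it generates. It follows that $e$ is central in $\Linf(\GG_*)$.

On the other hand $\varphi=\Tr_\lambda$ with $\lambda=\sr-\sd$ or $\lambda=\lambda_G$. In both cases $(\st_1,\lambda)=1$, by \eqref{rd}. So the inner automorphism $\Ad U_{\st_1}(\gamma)$ multiplies $\varphi$ by $|\gamma|^{-1}$. A non-zero central projection therefore has infinite weight, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSV} S.~Baaj, G.~Skandalis and S.~Vaes, Non-semi-regular quantum groups coming from number theory, \emph{Comm. Math. Phys.} \textbf{235} (2003), 139--167.

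\bibitem{BV} S.~Baaj and S.~Vaes, Double crossed products of locally compact quantum groups, \emph{J. Inst. Math. Jussieu} \textbf{4} (2005), 135--173.

\bibitem{BGNT} P.~Bieliavsky, V.~Gayral, S.~Neshveyev and L.~Tuset, Quantization of subgroups of the affine group, \emph{J. Funct. Anal.} \textbf{280} (2021), 108844.

\bibitem{Col} R.~F.~Coleman, Dilogarithms, regulators and $p$-adic $L$-functions, \emph{Invent. Math.} \textbf{69} (1982), 171--208.

\bibitem{DJM} K.~De Commer, G.~Janssens and W.~Malfait, Haar measure for totally positive split real semisimple quantum groups of classical type, arXiv:2610.13213.

\bibitem{DSSV} K.~De Commer, G.~Schrader, A.~Shapiro and C.~Voigt, Quantum $SL^+(N,\mathbb{R})$ as a locally compact quantum group, preprint.

\bibitem{FG} V.~V.~Fock and A.~B.~Goncharov, The quantum dilogarithm and representations of quantum cluster varieties, \emph{Invent. Math.} \textbf{175} (2009), 223--286.

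\bibitem{FZ} S.~Fomin and A.~Zelevinsky, Double Bruhat cells and total positivity, \emph{J. Amer. Math. Soc.} \textbf{12} (1999), 335--380.

\bibitem{GK} S.~Garoufalidis and R.~Kashaev, Quantum dilogarithms over local fields and invariants of 3-manifolds, arXiv:2306.01331.

\bibitem{Jon} D.~Jondreville, A locally compact quantum group arising from quantization of the affine group of a local field, arXiv:1806.06565.

\bibitem{Kas} R.~M.~Kashaev, Quantization of Teichm\"uller spaces and the quantum dilogarithm, \emph{Lett. Math. Phys.} \textbf{43} (1998), 105--115.

\bibitem{KS} P.~Kasprzak and P.~M.~So{\l}tan, Embeddable quantum homogeneous spaces, \emph{J. Math. Anal. Appl.} \textbf{411} (2014), 574--591. Numbering refers to the arXiv version.

\bibitem{KV} J.~Kustermans and S.~Vaes, Locally compact quantum groups, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{33} (2000), 837--934.

\bibitem{KVvN} J.~Kustermans and S.~Vaes, Locally compact quantum groups in the von Neumann algebraic setting, \emph{Math. Scand.} \textbf{92} (2003), 68--92.

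\bibitem{Lus} G.~Lusztig, Total positivity in reductive groups, in \emph{Lie Theory and Geometry}, Birkh\"auser, 1994, 531--568.

\bibitem{PW} P.~Podle\'s and S.~L.~Woronowicz, Quantum deformation of Lorentz group, \emph{Comm. Math. Phys.} \textbf{130} (1990), 381--431.

\bibitem{Ron} M.~Ronan, \emph{Lectures on Buildings}, Academic Press, 1989.

\bibitem{Soi} Y.~Soibelman, Quantum $p$-adic spaces and quantum $p$-adic groups, arXiv:0704.2890.

\bibitem{Wor} S.~L.~Woronowicz, Quantum `$az+b$' group on complex plane, \emph{Internat. J. Math.} \textbf{12} (2001), 461--503.

\end{thebibliography}

\end{document}
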